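\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathbb G}
\newcommand{\hG}{\widehat{\mathbb G}}
\newcommand{\hH}{\widehat{\mathbb H}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ot}{\otimes}
\newcommand{\vtp}{\,\overline{\otimes}\,}
\newcommand{\oW}{\overline W}

\title[Minimal injective extensions beyond Kac type]{Boundary actions of discrete quantum groups and minimal injective extensions beyond Kac type}
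\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for discrete quantum groups of Kac type, unique stationary SAT states exclude all proper injective intermediate subalgebras of the crossed product, and not only the equivariantly injective ones. We then prove a criterion that does not assume Kac type. It is sharp for the orthogonal free quantum groups: the crossed product by the Poisson boundary is a minimal injective extension of $L^\infty(O_F^+)$ exactly when $F$ satisfies an explicit inequality. As an application of the criterion, $L^\infty(O_F^+)$ is a factor for every $F$ of size at least three.
\end{abstract}

\maketitle

\section{Introduction}

Boundary actions, which go back to Furstenberg \cite{Fur}, are a main source of amenable actions of non-amenable groups. Their crossed products are therefore injective extensions of group von Neumann algebras. Poisson boundaries of discrete quantum groups were defined by Izumi \cite{I}, and those of the orthogonal free quantum groups were identified in \cite{VV,VVV}. Topological boundaries and unique stationarity were developed in this setting in \cite{KKSV,HHN}.

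Hartman and Kalantar \cite{HK} discovered that unique stationarity can force such an extension to be minimal. Kalantar, Khosravi and Moakhar \cite[Theorem 5.2]{KKM} proved a quantum version. They consider a discrete quantum group $\G$ of Kac type, a closed quantum subgroup $\hH$ of $\hG$, and a relative Yetter--Drinfeld algebra $\cN$ with a SAT state that is the only $\hH$-invariant stationary state on a dense $C^*$-subalgebra. Their conclusion is that $L^\infty(\hG)\subset\G\ltimes\cN$ has no proper $\hH$-injective intermediate subalgebra. Related rigidity results were obtained later in \cite{Hou,Zh1,ASJ}, in the tracial or unimodular setting.

The result of \cite{KKM} has two restrictions: only $\hH$-injective subalgebras are excluded, and $\G$ must be of Kac type. Theorem~\ref{kac} removes the first. Under the same hypotheses, no proper intermediate subalgebra is injective. Theorem~\ref{general} reaches this conclusion for an arbitrary discrete quantum group, provided that the random walk contracts the boundary faster than the modular matrices typically grow.

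Our main result (Theorem~\ref{main}) shows that such a proviso is unavoidable, and finds the exact range in the principal examples. Let $\G$ be the dual of $O_F^+$, where $F\in GL_N(\mathbb C)$, $F\overline F=\pm1$ and $N\ge3$. Put $Q_1=F^*F$ and define $q\in(0,1)$ by $q+q^{-1}=\Tr Q_1$. We prove that the crossed product by the Poisson boundary is a minimal injective extension of $L^\infty(O_F^+)$ if and only if
\begin{equation}\label{threshold}
2\Tr(Q_1\log Q_1)\le (q^{-1}-q)\log q^{-1}.
\end{equation}
The case covered by \cite{KKM} is $Q_1=1$. When \eqref{threshold} fails, the inclusion is quasi-split, although the boundary is still SAT and uniquely stationary. Hence \cite[Theorem 5.2]{KKM} is false without the Kac assumption, even for trivial $\hH$.

A different stationary state on the same boundary gives a minimal injective extension for every $F$ (Theorem~\ref{minus}). We deduce that $L^\infty(O_F^+)$ is always a factor when $N\ge3$. Vaes and Vergnioux \cite{VV} proved this for $\|F\|^2\le\Tr(F^*F)/\sqrt5$, and to our knowledge the general case was open. We do not know a necessary and sufficient condition for minimality for arbitrary $\G$.

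Several of the tools have earlier sources. Averaging over a compact quantum group of Kac type is a standard device for multipliers (see \cite{DKV}). Lemma~\ref{twist} expresses the stationarity of a hyperstate, as in the theory of Das and Peterson \cite{DP} and its non-tracial extension by Zhou \cite{Zh2}. Lemma~\ref{rate} is a relative of the cancellation estimates in \cite{VV,KKSV}. Deriving a split property from summability is an idea from modular nuclearity \cite{BDL}.

Five sections follow this introduction. Section~\ref{s2} fixes notation. Section~\ref{s3} treats Kac type, and Section~\ref{s4} contains the general criterion. In Section~\ref{s5} we prove the facts we need about boundaries of orthogonal free quantum groups. The applications, including the main theorem, are in Section~\ref{s6}.

\section{Preliminaries}\label{s2}

In this section we collect the notation and standard facts used below. Ucp maps and conditional expectations are not assumed to be normal. We write $|x|^2=x^*x$.

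\subsection*{Discrete quantum groups}
We follow the conventions of \cite{VVV}. Let $\G$ be a discrete quantum group with counit $\epsilon$, let $\cL=L^\infty(\hG)$, and let $h$ be the Haar state of $\cL$. We have $\ell^\infty(\G)=\prod_sB(H_s)$, and the multiplicative unitary is $W=\bigoplus_sU^s$, where $U^s=(u^s_{ki})\in B(H_s)\ot\cL$ are the irreducible corepresentations. Their coefficients span a weak* dense $*$-algebra $\cO$.

Let $Q=(Q_s)_s$ be the family of modular matrices, so that $\Delta(Q)=Q\ot Q$. Set
\[
d_s=\Tr Q_s=\Tr Q_s^{-1},\qquad \phi_s^{\pm}=d_s^{-1}\Tr(Q_s^{\pm1}\,\cdot\,).
\]
Kac type means $Q=1$. We use orthonormal eigenbases of $Q_s$. In formulas for matrix coefficients, $Q_i$ denotes the eigenvalue belonging to the index $i$. Coefficients of different $U^s$ are orthogonal, and for fixed $s$ and $x\in\cL$,
\begin{gather}
h(u_{ki}^*u_{lj})=\delta_{kl}\delta_{ij}\,Q_k^{-1}/d_s,\qquad h(u_{ki}u_{lj}^*)=\delta_{kl}\delta_{ij}\,Q_i/d_s,\label{orth}\\
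\sum_kQ_k\,u_{ki}u_{kj}^*=\delta_{ij}Q_i,\qquad \sum_iQ_i^{-1}u_{ki}^*u_{li}=\delta_{kl}Q_k^{-1},\label{conj}\\
h(u_{ki}^*x)=(Q_kQ_i)^{-1}h(xu_{ki}^*).\label{kms}
\end{gather}

\subsection*{Actions and crossed products}
Let $\alpha$ be a left action of $\G$ on a unital $C^*$-algebra or a von Neumann algebra, and let $\alpha_s$ be its component in $B(H_s)$. The \emph{Poisson map} of a state $\eta$ is $P_\eta=(\id\ot\eta)\alpha$, so $\epsilon\circ P_\eta=\eta$. For a state $\mu\in\ell^1(\G)$, we call $\eta$ \emph{$\mu$-stationary} if $\mu\circ P_\eta=\eta$. A normal state $\nu$ is \emph{SAT} if the states $\omega\circ P_\nu$, with $\omega\in\ell^1(\G)$ a state, are norm dense in the normal states. In that case $P_\nu$ is injective.

The Poisson boundary $H^\infty(\G,\mu)=\{x\in\ell^\infty(\G):(\id\ot\mu)\Delta(x)=x\}$ is a $\G$-von Neumann algebra for the Choi--Effros product, which satisfies $x^*\cdot x\ge x^*x$. The restriction of $\epsilon$ to it is SAT, and its crossed product is injective (see \cite{I,KNR} and \cite[Section 4]{KKM}).

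For a $\G$-von Neumann algebra $\cN$, we regard $\cL$ and $\cN$ as subalgebras of $\cM=\G\ltimes\cN$. Then $\alpha(a)=W^*(1\ot a)W$ for $a\in\cN$, and $\cO\cN$ spans a weak* dense $*$-subalgebra. The faithful normal conditional expectation $E:\cM\to\cN$ is given by $E(ca)=h(c)a$ for $c\in\cL$ and $a\in\cN$. We write $\tilde\nu=\nu\circ E$. The following term is borrowed from \cite{HK}.

\begin{definition}
The inclusion $\cL\subset\cM$ is \emph{tight} if $\cN$ has a weak* dense $*$-subalgebra that is fixed pointwise by every ucp map $\Phi:\cM\to\cM$ with $\Phi|_\cL=\id$.
\end{definition}

Any such $\Phi$ is $\cL$-bimodular, and therefore
\begin{equation}\label{equiv}
(\id\ot\Phi)\big(W^*(1\ot x)W\big)=W^*(1\ot\Phi(x))W\qquad(x\in\cM).
\end{equation}
We say that $\cM$ is a \emph{minimal injective extension} of $\cL$ if $\cM$ is injective and no von Neumann algebra $\cL\subseteq M\subsetneq\cM$ is injective.

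\begin{lemma}\label{tight}
If $\cL\subset\cM$ is tight, then no von Neumann algebra $\cL\subseteq M\subsetneq\cM$ is the range of a conditional expectation from $\cM$. In particular, none is injective. Moreover, $\cL'\cap\cM=Z(\cM)$.
\end{lemma}
\begin{proof}
A conditional expectation onto $M$ fixes $\cL$, so its range contains a weak* dense subalgebra of $\cN$. Hence $M=\cM$. For the last claim, take $\Phi=\operatorname{Ad}v$ with $v$ a unitary in $\cL'\cap\cM$.
\end{proof}

The expectation $E$ is equivariant only in Kac type \cite[Lemma 2.1]{KKM}. In general we have the following substitute.

\begin{lemma}\label{twist}
For all $s$ and $x\in\cM$, we have $(\id\ot E)\big(U^{s*}(Q_s^2\ot x)U^s\big)=\alpha_s(E(x))$.
\end{lemma}
\begin{proof}
For $c\in\cL$, \eqref{kms} and \eqref{conj} give
\[
\sum_kQ_k^2\,h(u_{ki}^*cu_{kj})=Q_i^{-1}h\Big(c\sum_kQ_ku_{kj}u_{ki}^*\Big)=\delta_{ij}h(c).
\]
Since $(1\ot a)U^s=U^s\alpha_s(a)$ for $a\in\cN$, the identity holds for $x=ca$. Both sides are normal in $x$.
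\end{proof}

\section{Unique stationary SAT states in Kac type}\label{s3}

In this section $\G$ is of Kac type, and $\hH$ is a closed quantum subgroup of $\hG$ with bicharacter $\oW\in\ell^\infty(\G)\vtp L^\infty(\hH)$. Following \cite{KKM}, a \emph{relative Yetter--Drinfeld algebra} is a von Neumann algebra $\cN$ with left actions $\alpha$ of $\G$ and $\lambda$ of $\hH$ such that
\begin{equation}\label{YD}
\oW_{12}\big((\id\ot\lambda)\alpha(a)\big)\oW_{12}^*=(\Sigma\ot\id)(\id\ot\alpha)\lambda(a),
\end{equation}
where $\Sigma$ is the flip. A $C^*$-subalgebra is \emph{invariant} if the action restricts to a continuous action on it.

We first isolate the argument that concludes the proof of \cite[Theorem 5.2]{KKM}.

\begin{lemma}\label{schwarz}
Let $\sA\subset\cN$ be a unital $C^*$-subalgebra, $B$ a unital $C^*$-algebra, $\pi:\sA\to B$ a unital $*$-homomorphism, and $\Psi:\sA\to B$ ucp. If a faithful ucp map $\mathcal E:B\to\cN$ satisfies $\mathcal E\pi=\mathcal E\Psi=\id_\sA$, then $\Psi=\pi$.
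\end{lemma}
\begin{proof}
The algebra $\pi(\sA)$ lies in the multiplicative domain of $\mathcal E$. By the Schwarz inequality, $\mathcal E(|\Psi(a)-\pi(a)|^2)\le\mathcal E\Psi(a^*a)-a^*a=0$.
\end{proof}

\begin{theorem}\label{kac}
Let $\G$ be of Kac type, and let $\cN$ be a relative Yetter--Drinfeld algebra with a $\G$-SAT state $\nu$ and a weak* dense unital $C^*$-subalgebra $\sA$. Assume that
\begin{itemize}
\item[(i)] $\nu$ is $\hH$-invariant;
\item[(ii)] $\nu$ is $\mu$-stationary for some state $\mu\in\ell^1(\G)$;
\item[(iii)] $\sA$ is invariant under $\G$ and under $\hH$;
\item[(iv)] $\nu|_\sA$ is the only $\hH$-invariant $\mu$-stationary state on $\sA$.
\end{itemize}
Then $\cL\subset\G\ltimes\cN$ is tight. In particular, it has no proper injective intermediate von Neumann subalgebra.
\end{theorem}
\begin{proof}
The quantum group $\hH$ is of Kac type. Let $\tau$ be its Haar trace. By \eqref{conj} and \eqref{kms}, for every unitary corepresentation $X$ of $\hH$ and $c\in L^\infty(\hH)$,
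\begin{equation}\label{av}
(\tau\ot\id)\big(X^*(c\ot1)X\big)=(\tau\ot\id)\big(X(c\ot1)X^*\big)=\tau(c)1 .
\end{equation}
This applies to the flip of $\oW$. It also applies to the unitary implementation $X$ of $\lambda$ \cite{V}, for which $\lambda(a)=X(1\ot a)X^*$.

For $y\in L^\infty(\hH)\vtp\cN$, put $\mathcal E(y)=(\tau\ot\id)(X^*yX)$. This is a faithful normal ucp map, and $\mathcal E(\lambda(a)(c\ot1))=\tau(c)a$ by \eqref{av}. The elements $\lambda(a)(c\ot1)$ with $a\in\sA$ span a weak* dense subspace, so $\mathcal E$ takes values in $\cN$.

Slicing \eqref{YD} by a state $\eta$ on $\sA$ gives
\begin{equation}\label{slice}
\oW^*\,\Sigma\big((\id\ot P_\eta)\lambda(a)\big)\,\oW=(\id\ot\id\ot\eta)(\id\ot\lambda)\alpha(a)\qquad(a\in\sA).
\end{equation}
For $\eta=\nu$ the right side is $P_\nu(a)\ot1$, by (i). Together with \eqref{av}, this proves
\begin{equation}\label{PE}
P_\nu(\mathcal E(y))=(\id\ot\tau)\Big(\oW^*\,\Sigma\big((\id\ot P_\nu)(y)\big)\,\oW\Big)
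\end{equation}
for $y=\lambda(a)(c\ot1)$, and hence for all $y$.

Now let $\Phi:\cM\to\cM$ be ucp with $\Phi|_\cL=\id$. The map $\Psi=E\Phi|_\sA$ is $\G$-equivariant by \eqref{equiv} and Lemma~\ref{twist}. Thus $P_\nu\Psi=P_\eta$, where $\eta=\nu\Psi$. The state $\bar\eta=(\tau\ot\eta)\lambda$ on $\sA$ is $\hH$-invariant. Put $\bar\Psi=\mathcal E\circ(\id\ot\Psi)\circ\lambda:\sA\to\cN$. Then \eqref{PE} and \eqref{slice} give $P_\nu\bar\Psi=P_{\bar\eta}$. By (ii),
\[
\mu\circ P_{\bar\eta}=\nu\circ\bar\Psi=\epsilon\circ P_{\bar\eta}=\bar\eta .
\]
Hence $\bar\eta=\nu|_\sA$ by (iv), so $P_\nu\bar\Psi=P_\nu$ on $\sA$. Since $P_\nu$ is injective, $\bar\Psi=\id_\sA$.

Lemma~\ref{schwarz} now gives $(\id\ot\Psi)\lambda=\lambda$ on $\sA$. The slices of $\lambda(\sA)$ span a norm dense subspace of $\sA$, so $\Psi=\id_\sA$. Applying Lemma~\ref{schwarz} again, this time with $E$, we obtain $\Phi|_\sA=\id$.
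\end{proof}

An $\hH$-injective intermediate subalgebra is the range of a conditional expectation, so Theorem~\ref{kac} contains \cite[Theorem 5.2]{KKM}.

\section{Stationary states beyond Kac type}\label{s4}

In this section $\G$ is arbitrary. Lemma~\ref{twist} introduces the unbounded weight $Q^2$, which we control by a spectral cutoff.

Let $\nu$ be a faithful normal state on a $\G$-von Neumann algebra $\cN$. For $n\ge1$, let $\mu_n\in\ell^1(\G)$ be a state for which $\nu$ is stationary, let $0\le\omega_n\le\mu_n$, and let $\Lambda_n>0$. Put $f_n=1_{(0,\Lambda_n]}(Q)\in\ell^\infty(\G)$ and
\begin{equation}\label{chi}
\chi_n(x)=(\omega_n\ot\tilde\nu)\big(W^*(f_nQ^2\ot x)W\big)\qquad(x\in\cM).
\end{equation}
By Lemma~\ref{twist} and stationarity, $0\le\chi_n\le\tilde\nu$. By \eqref{orth}, $\chi_n(1)=\sum_s\omega_n(1_{H_s})\phi_s^+(f_n)$.

\begin{theorem}\label{general}
Let $\G$ be any discrete quantum group, and let $\cA\subset\cN$ be a weak* dense $*$-subalgebra. With the notation above, assume that
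\begin{itemize}
\item[(a)] for each $a\in\cA$ there are $a_n\in\ell^\infty(\G)$ such that
\[
\Lambda_n^2\,\big\|(\omega_n\ot\id)\big(|\alpha(a)-a_n\ot1|^2\big)\big\|\longrightarrow0;
\]
\item[(b)] $\sum_s\omega_n(1_{H_s})\phi^+_s(f_n)\to1$, or, more generally, $\chi_n\to\gamma\tilde\nu$ pointwise for some $\gamma>0$.
\end{itemize}
Then $\cL\subset\G\ltimes\cN$ is tight. In particular, it has no proper injective intermediate von Neumann subalgebra.
\end{theorem}
\begin{proof}
The first form of (b) implies the second, because $\|\tilde\nu-\chi_n\|=1-\chi_n(1)$. Let $\Phi$ be ucp with $\Phi|_\cL=\id$, and let $a\in\cA$. Put $x=\Phi(a)-a$ and $D_n=\alpha(a)-a_n\ot1$. By \eqref{equiv},
\[
W^*(1\ot x)W=(\id\ot\Phi)(D_n)-D_n.
\]
Using $f_nQ^2\le\Lambda_n^2$ and then the Schwarz inequality, we get
\begin{align*}
\chi_n(x^*x)&\le\Lambda_n^2\,(\omega_n\ot\tilde\nu)\big(|(\id\ot\Phi)(D_n)-D_n|^2\big)\\
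&\le2\Lambda_n^2\,(\tilde\nu\Phi+\tilde\nu)\big((\omega_n\ot\id)(|D_n|^2)\big)
\le4\Lambda_n^2\,\|(\omega_n\ot\id)(|D_n|^2)\|.
\end{align*}
Hence $\gamma\tilde\nu(x^*x)=0$. Since $\tilde\nu$ is faithful, $x=0$.
\end{proof}

\section{Boundaries of orthogonal free quantum groups}\label{s5}

In this section $\hG=O_F^+$, where $F\in GL_N(\mathbb C)$, $F\overline F=\pm1$ and $N\ge3$. The irreducible corepresentations $U^n$, $n\ge0$, obey the fusion rules of $SU(2)$. The eigenvalue list of $Q_1$ is that of $F^*F$, and it is invariant under inversion.

Define $g(\beta)>0$ by $2\cosh g(\beta)=\Tr Q_1^\beta$. Then $q=e^{-g(1)}$, and the fusion rules give
\begin{equation}\label{growth}
\Tr Q_n^{\beta}=\Tr Q_n^{-\beta}=\frac{\sinh((n+1)g(\beta))}{\sinh g(\beta)},\qquad q^{-n}\le d_n\le\frac{q^{-n}}{1-q^2}.
\end{equation}
The first formula extends analytically to complex $\beta$ near $1$. Differentiating the definition of $g$ shows that \eqref{threshold} is equivalent to $2g'(1)\le g(1)$. Also $\|Q_n\|\le\|Q_1\|^n$, and
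\begin{equation}\label{gap}
q\|Q_1\|<1,
\end{equation}
because $\|Q_1\|+\|Q_1\|^{-1}<\Tr Q_1$ when $N\ge3$.

We recall the description of the boundary from \cite{BDV,VVV}. For a suitable sign $\varsigma$, the quantum group $O_F^+$ is monoidally equivalent to $SU_{\varsigma q}(2)$. Let $V_n$ be the irreducible modules of the latter, and $R$ their modular matrices. The space $V_1$ has an orthonormal basis with $Re_\pm=q^{\pm1}e_\pm$, in which the invariant vector of $V_1\ot V_1$ is $e_-\ot e_+-\varsigma q\,e_+\ot e_-$. The subspace $V_n\subset V_1^{\ot n}$ is orthogonal to this vector in every pair of adjacent positions. It therefore has the orthonormal basis
\begin{equation}\label{basis}
e^n_b=\binom nb_{q^2}^{-1/2}\sum_\sigma(\varsigma q)^{\operatorname{inv}(\sigma)}e_\sigma\qquad(0\le b\le n).
\end{equation}
Here $\sigma$ runs over the words with $b$ letters $+$ and $n-b$ letters $-$, and $\operatorname{inv}(\sigma)$ counts the pairs in which a $-$ precedes a $+$. The eigenvalue of $R$ at $e^n_b$ is $R_b=q^{2b-n}$.

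The equivalence and its inverse give $*$-algebras $\mathcal Z$ and $\mathcal Y$. Their linear bases are the entries of unitaries
\[
Z^n=(z^n_{bi})\in B(H_n,V_n)\ot\mathcal Z,\qquad Y^n=(y^n_{kb})\in B(V_n,H_n)\ot\mathcal Y .
\]
If $\iota_H:H_p\to H_m\ot H_n$ and $\iota_V:V_p\to V_m\ot V_n$ are corresponding intertwiners, then
\[
Z^m_{13}Z^n_{23}\,\iota_H=\iota_VZ^p,\qquad Y^m_{13}Y^n_{23}\,\iota_V=\iota_HY^p .
\]
These algebras carry faithful KMS states $\varphi_Z,\varphi_Y$ that vanish on the entries with $n\ge1$. The relations \eqref{orth}--\eqref{kms} hold for them, with the eigenvalue $R_b$ attached to the index $b$. Both algebras are graded by giving $z^n_{bi}$ and $y^n_{kb}$ degree $2b-n$.

Let $\cA=\operatorname{span}\{z^{2m}_{mi}\}$ be the degree zero part of $\mathcal Z$, and let $\sA$ be its norm closure in the GNS representation of $\varphi_Z$. Then $\G$ acts on $\sA$ by $\alpha_n(a)=Z^{n*}(1\ot a)Z^n$, and $\nu^+=\varphi_Z|_\sA$ is $\phi_1^+$-stationary. By \cite{VVV}, $\sA$ is the Gromov boundary of \cite{VV}, and $P_{\nu^+}$ identifies the weak closure of $\sA$ with the Poisson boundary $H^\infty(\G):=H^\infty(\G,\phi_1^+)$.

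\begin{lemma}\label{rate}
For each $a\in\cA$ there are $C>0$ and $a_n\in B(H_n)$ such that
\[
\big\|(\phi_n^-\ot\id)\big(|\alpha_n(a)-a_n\ot1|^2\big)\big\|\le C(n+1)q^{2n}\qquad(n\ge0).
\]
\end{lemma}
\begin{proof}
The elements with this property form a linear space containing $1$. Fix $m\ge1$, let $\mathsf e$ be the projection onto $\mathbb Ce^m_m$, and put $p=Z^{m*}(\mathsf e\ot1)Z^m$. The entries $z^{m*}_{mi}z^m_{mj}$ of $p$ have the same span as the products $z^m_{0i}z^m_{mj}$. This span contains every $z^{2m}_{mi}$, because $e^m_0\ot e^m_m$ is not orthogonal to $V_{2m}$. It therefore suffices to treat the entries of $p$.

Let $t_H$ and $t_V$ be the projections onto $H_{m+n}\subset H_m\ot H_n$ and $V_{m+n}\subset V_m\ot V_n$. With $Z=Z^m_{13}Z^n_{23}$, we have
\[
D:=(\id\ot\alpha_n)(p)-t_H\ot1=Z^*\big((\mathsf e\ot1-t_V)\ot1\big)Z .
\]
Write $\mathrm T=\Tr((R\ot R)^{-1}\,\cdot\,)$ on $B(V_m\ot V_n)$. The second relation in \eqref{conj} gives
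\begin{equation}\label{Dsum}
d_n\sum_{i,j}Q_j^{-1}(\phi_n^-\ot\id)(|D_{ij}|^2)=\mathrm T\big((\mathsf e\ot1-t_V)^2\big)1,
\end{equation}
where $i,j$ index the basis of $H_m$ and $D_{ij}=\alpha_n(p_{ij})-(t_H)_{ij}\ot1$.

By \eqref{basis}, for $b\ge m$,
\[
\pi_b:=\|(\mathsf e\ot1)e^{m+n}_b\|^2=\prod_{r=0}^{m-1}\frac{1-q^{2(b-r)}}{1-q^{2(m+n-r)}}\ge1-mq^{2(b-m)}.
\]
The same lower bound holds for $b<m$, where $\pi_b=0$. Both projections commute with $R\ot R$, and $\mathrm T(\mathsf e\ot1)=q^{-m}d_n\le d_{m+n}=\mathrm T(t_V)$. Therefore
\[
\mathrm T\big((\mathsf e\ot1-t_V)^2\big)\le2\sum_{b=0}^{m+n}q^{m+n-2b}(1-\pi_b)\le2m(m+n+1)q^{n-m}.
\]
All terms in \eqref{Dsum} are positive and $d_n\ge q^{-n}$, so the estimate follows.
\end{proof}

The uniqueness of $\nu^+$ in the next lemma is due to \cite[Theorem 7.2]{KKSV}.

\begin{lemma}\label{stat}
For each sign, $\sA$ has a unique $\phi_1^\pm$-stationary state $\nu^\pm$. It is $\phi_n^\pm$-stationary for all $n$, and for $a\in\cA$,
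\begin{equation}\label{limits}
\|(\phi_n^\pm\ot\id)\alpha(a)-\nu^\pm(a)1\|\to0,\qquad\phi_n^\pm\big(|P_{\nu^\pm}(a)|^2\big)\to\nu^\pm(a^*a).
\end{equation}
Moreover, $P_{\nu^\pm}:\sA\to H^\infty(\G,\phi_1^\pm)$ is an injective equivariant $*$-homomorphism, and $\epsilon$ is faithful on $H^\infty(\G,\phi_1^\pm)$.
\end{lemma}
\begin{proof}
Fix a sign and omit it from the notation. We have $\phi_n^+\le\|Q_1\|^{2n}\phi_n^-$. So Lemma~\ref{rate} and \eqref{gap} give, for either sign,
\[
\delta_n:=\big\|(\phi_n\ot\id)\big(|\alpha_n(a)-a_n\ot1|^2\big)\big\|\to0 .
\]
By the Schwarz inequality, $\|(\phi_n\ot\id)\alpha(a)-\phi_n(a_n)1\|^2\le\delta_n$.

A $\phi_1$-stationary state $\nu$ exists by the Markov--Kakutani theorem. By the fusion rules, $\phi_n$ is an affine combination of convolution powers of $\phi_1$, so $\nu$ is $\phi_n$-stationary. Thus $\nu(a)=\lim\phi_n(a_n)$, which gives uniqueness and the first limit. The second limit follows from
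\[
\nu(a^*a)-\phi_n(|P_\nu(a)|^2)=(\phi_n\ot\nu)\big(|\alpha(a)-P_\nu(a)\ot1|^2\big)\le\delta_n .
\]

Every $\phi_n$ agrees with $\epsilon$ on $H^\infty(\G,\phi_1)$, so $\epsilon$ is faithful there. Also
\[
0\le\epsilon\big(P_\nu(a^*a)-P_\nu(a)^*\cdot P_\nu(a)\big)\le\nu(a^*a)-\phi_n(|P_\nu(a)|^2)\to0.
\]
Hence $P_\nu$ is multiplicative. Its range is a unital $\G$-$C^*$-algebra, so it has a $\phi_1^+$-stationary state. This state pulls back to $\nu^+$, which is faithful. Hence $P_\nu$ is injective.
\end{proof}

Let $\cN^\pm$ be the weak closure of $\sA$ in $H^\infty(\G,\phi_1^\pm)$, with its faithful normal state $\nu^\pm$. Put $\cM^\pm=\G\ltimes\cN^\pm$. Thus $\cN^+=H^\infty(\G)$.

\begin{lemma}\label{model}
There is a normal embedding $\cM^+\to\mathcal Y''\vtp\mathcal Z''$ that carries $\tilde\nu^+$ to $\varphi_Y\ot\varphi_Z$ and is given by
\[
u^n_{ki}\mapsto\sum_by^n_{kb}\ot z^n_{bi},\qquad a\mapsto1\ot a\quad(a\in\cA).
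\]
Its range contains the elements $u^{n,b}_{ki}:=y^n_{kb}\ot z^n_{bi}$. Both $\cM^+$ and $\cM^-$ are injective.
\end{lemma}
\begin{proof}
The unitaries $Y^n_{12}Z^n_{13}$ obey the multiplication rules of the $U^n$ and implement $\alpha$ on $1\ot\cA$. So the formulas define a $*$-homomorphism on $\operatorname{span}\cO\cA$. It intertwines the two faithful normal states, and hence extends to a normal embedding.

For $z\in\mathcal Z$, we have $y^n_{kb}\ot z=\sum_ju^n_{kj}(1\ot z^{n*}_{bj}z)$. Thus the image of $\operatorname{span}\cO\cA$ is spanned by the tensors $y\ot z$ with $y,z$ homogeneous of equal degree. This proves the claim about the range. It also shows that the reduced crossed product $\G\ltimes_r\sA$ is the fixed point algebra of a circle action on $\overline{\mathcal Y}\ot_{\min}\overline{\mathcal Z}$.

The norm closures $\overline{\mathcal Y}$ and $\overline{\mathcal Z}$ carry ergodic actions of the coamenable quantum group $SU_{\varsigma q}(2)$, so they are nuclear \cite{DLRZ}. Hence $\G\ltimes_r\sA$ is nuclear. Each $\cM^\pm$ is generated by a representation of this algebra, and is therefore injective.
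\end{proof}

\section{Examples and applications}\label{s6}

In this section we apply Theorems~\ref{kac} and~\ref{general}, and prove that the second is sharp for orthogonal free quantum groups.

\subsection{Quantum groups of Kac type}
The following result is proved in \cite[Theorem 6.2]{KKM} for $\hG$-injective extensions only.

\begin{corollary}
Let $\G$ be of Kac type. Let $\mu$ be a generating probability measure on $\operatorname{Irr}(\hG)$ whose classical Poisson boundary is trivial, and put $\phi_\mu=\sum_s\mu(s)\phi_s^+$. Then $\G\ltimes H^\infty(\G,\phi_\mu)$ is a minimal injective extension of $L^\infty(\hG)$.
\end{corollary}
\begin{proof}
The crossed product is injective. Conditions (i)--(iv) hold with $\hH=\hG$ by \cite{HHN}, as verified in the proof of \cite[Theorem 6.2]{KKM}. Apply Theorem~\ref{kac}.
\end{proof}

\subsection{Factoriality of $L^\infty(O_F^+)$}
From now on we use the notation and assumptions of Section~\ref{s5}.

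\begin{theorem}\label{minus}
For every $F$, the inclusion $L^\infty(O_F^+)\subset\cM^-$ is tight, and $\cM^-$ is a minimal injective extension of $L^\infty(O_F^+)$. The algebra $L^\infty(O_F^+)$ is a non-injective factor.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{general} with $\omega_n=\mu_n=\phi_n^-$ and $\Lambda_n=\|Q_1\|^n$. Condition (b) holds because $f_n=1$ on $H_n$. Condition (a) follows from Lemma~\ref{rate} and \eqref{gap}. With Lemma~\ref{model}, this proves the first assertion. Since $\cL\ne\cM^-$, the algebra $\cL$ is not injective.

Let $c\in Z(\cL)$. By Lemma~\ref{tight}, $c$ commutes with $\cA$. Fix $n\ge1$ and put $\hat c=(\id\ot h)(U^{n*}(1\ot c))$. Applying $\id\ot E$ to $U^{n*}(1\ot ac)=U^{n*}(1\ot ca)$ gives
\[
\alpha_n(a)(\hat c\ot1)=\hat c\ot a\qquad(a\in\cA).
\]
Suppose that the range of $\hat c$ contains a unit vector $\zeta$. Since $\alpha_n(a)=Z^{n*}(1\ot a)Z^n$, each element $v=\sum_i\zeta_iz^n_{bi}$, $0\le b\le n$, commutes with $\cA$. In particular $v$ commutes with $x=v^*v$ and $y=vv^*$.

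It follows that $xy=yx$, that $x^2=v^*yv=yx$, and that $y^2=vxv^*=xy$. So $(x-y)^2=0$, and $x=y$. Applying $\varphi_Z$ gives $R_b^{-1}=\langle Q_n\zeta,\zeta\rangle$ for every $b$. This is impossible, since $R_0\ne R_n$. Thus $\hat c=0$ for all $n\ge1$, and $c$ is a scalar.
\end{proof}

\subsection{The Poisson boundary}
We write $\nu=\nu^+$, $P=P_\nu$ and $\cM=\cM^+=\G\ltimes H^\infty(\G)$. Set
\[
\Lambda_n=q^{-n/2}/n,\qquad f_n=1_{(0,\Lambda_n]}(Q).
\]

\begin{lemma}\label{clt}
If $2g'(1)<g(1)$, then $\phi_n^+(f_n)\to1$. If $2g'(1)=g(1)$, then $\phi_n^+(f_nP(a))\to\frac12\nu(a)$ for every $a\in\cA$.
\end{lemma}
\begin{proof}
Let $X_n=(\log Q_n-ng'(1))/\sqrt n$. By \eqref{growth} with $\beta=1+it/\sqrt n$, we have $\phi_n^+(e^{itX_n})\to e^{-g''(1)t^2/2}$. On $H_n$, the projection $f_n$ is the spectral projection of the event
\[
X_n\le\sqrt n\,\big(\tfrac12g(1)-g'(1)\big)-n^{-1/2}\log n .
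\]
The first claim follows.

Assume equality. Then $Q_1\ne1$, and we claim that $g''(1)>0$. Let $x_i$ be the logarithms of the eigenvalues of $Q_1$. At $\beta=1$, the function $\Tr Q_1^\beta$ and its first two derivatives have the values
\[
\rho=\sum_i\cosh x_i,\qquad\rho'=\sum_ix_i\sinh x_i,\qquad\rho''=\sum_ix_i^2\cosh x_i>0.
\]
Two applications of the Cauchy--Schwarz inequality give
\[
\rho'^2\le\rho''\Big(\rho-\sum_i\frac1{\cosh x_i}\Big)\le\rho''\Big(\rho-\frac{N^2}\rho\Big).
\]
Since $N\ge3$, we obtain $2g''(1)\sinh g(1)=\rho''-\rho\rho'^2/(\rho^2-4)>0$.

Next let $a\in\cA$ with $\nu(a)=0$, and let $t_n\to0$. Put $\psi_n^t=\Tr(Q_n^{1+it}\,\cdot\,)\in\ell^1(\G)$. For $n>m\ge1$, the fusion rules give
\[
\psi_n^t=\psi_m^t*\psi_{n-m}^t-\psi_{m-1}^t*\psi_{n-m-1}^t .
\]
Moreover, $|(\psi_m^t*\psi_k^t)(P(a))|\le d_k\|(\psi_m^t\ot\id)\alpha(a)\|$. Hence, by \eqref{growth},
\[
\limsup_n\big|\phi_n^+(Q^{it_n}P(a))\big|\le(1-q^2)^{-2}\sum_{r\in\{m-1,m\}}\|(\phi_r^+\ot\id)\alpha(a)\|.
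\]
The right side tends to $0$ as $m\to\infty$, by \eqref{limits}.

Consequently $\phi_n^+(e^{itX_n}P(a))\to\nu(a)e^{-g''(1)t^2/2}$ for all $a\in\cA$. For positive $a$, these are Fourier transforms of positive measures, because $X_n$ commutes with $Q_n$. L\'evy's continuity theorem and $g''(1)>0$ now give the second claim.
\end{proof}

\begin{proposition}\label{rigid}
If $2g'(1)\le g(1)$, then $\cL\subset\cM$ is tight.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{general} with $\mu_n=\phi_n^+$ and $\omega_n=\phi_n^+(f_n\,\cdot\,)$. We have $\omega_n\le\Lambda_n^2\phi_n^-$. By Lemma~\ref{rate}, the quantity in (a) is therefore at most $C\Lambda_n^4(n+1)q^{2n}=C(n+1)/n^4$. Also $\chi_n(1)=\phi_n^+(f_n)^2$. So if the inequality is strict, (b) follows from Lemma~\ref{clt}.

Assume equality. We show that $\chi_n\to\frac14\tilde\nu$. Since $\chi_n\le\tilde\nu$, it suffices to check this on the elements $ca$ with $c\in\cO$ and $a\in\cA$. We have
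\[
\chi_n(ca)=\phi_n^+\big(f_n\Theta_n(c)P(a)\big),\qquad\Theta_n(c)=(\id\ot h)\big(U^{n*}(f_nQ_n^2\ot c)U^n\big).
\]
As $\Theta_n(1)=\phi_n^+(f_n)1$, Lemma~\ref{clt} gives $\chi_n(a)\to\frac14\nu(a)$. It remains to show that $\|\Theta_n(u^m_{rs})\|\to0$ for $m\ge1$.

For odd $m$ these operators vanish. Let $m$ be even and $n\ge m/2$. Write an isometric intertwiner $H_n\to H_m\ot H_n$ as $\sum_re_r\ot\iota_r$, where $(e_r)$ is the basis of $H_m$ and the $\iota_r\in B(H_n)$ are contractions. The multiplication rules and \eqref{orth} give
\[
h(u^{n*}_{ki}u^m_{rs}u^n_{kj})=(\iota_r)_{kk}\,\overline{(\iota_s)_{ji}}\;Q_k^{-1}/d_n,
\qquad\text{so}\qquad\Theta_n(u^m_{rs})=\phi_n^+(f_n\iota_r)\,\iota_s^* .
\]
The same computation in $\mathcal Z$, for $a=z^m_{m/2,r}\in\cA$, shows that the component of $P(a)$ in $B(H_n)$ is $\kappa_n\iota_r^*$ for some scalar $\kappa_n$. By \eqref{limits}, $\liminf|\kappa_n|^2\ge\nu(a^*a)>0$. By Lemma~\ref{clt}, $\kappa_n\phi_n^+(f_n\iota_r^*)\to\frac12\nu(a)=0$. Hence $\phi_n^+(f_n\iota_r)\to0$, as required.
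\end{proof}

Represent $\cM$ on $L^2(\cM,\tilde\nu)$, with cyclic vector $\xi$. The inclusion $\cL\subset\cM$ is called \emph{quasi-split} if $x\ot x'\mapsto xx'$ extends to a normal representation of $\cL\vtp\cM'$.

Let $\Pi_n$ be the projection of $\cL$ onto the coefficients of $U^n$. We use the following theorem of Freslon \cite{Fre}, which holds for every $F$ considered here: $\|\Pi_n\|_{cb}$ is bounded by a polynomial in $n$.

\begin{proposition}\label{split}
If $2g'(1)>g(1)$, then $\cL\subset\cM$ is quasi-split.
\end{proposition}
\begin{proof}
We use the model of Lemma~\ref{model}. For $j,l\ge0$ and $n=j+l$, define a normal functional on $\cL\vtp\cM'$ by
\[
\theta_{j,l}(u^m_{ki}\ot x')=\delta_{mn}\langle u^{n,j}_{ki}x'\xi,\xi\rangle .
\]
On $\cO\odot\cM'$, the sum $\sum_{j,l}\theta_{j,l}$ is the state $x\ot x'\mapsto\langle xx'\xi,\xi\rangle$. It suffices to prove that $\sum\|\theta_{j,l}\|<\infty$. The sum is then a normal state, and its GNS representation is the required one.

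The element $u^{n,j}_{ki}$ is the component of $u^n_{ki}$ of degree $j-l$ in $\mathcal Z$. Taking adjoints reverses degrees, so $\|\theta_{j,l}\|=\|\theta_{l,j}\|$. We may therefore assume $l\ge n/2$.

Let $v=(k,i)$ index the entries of $U^j$, and let $w=(k',i')$ index those of $U^l$. Put
\[
u_v=u^j_{ki},\quad S_v=u^{j,j}_{ki},\quad u_w=u^l_{k'i'},\quad T_w=u^{l,0}_{k'i'},\quad Q_w=Q_{k'}Q_{i'} .
\]
By \eqref{orth} and \eqref{conj} for $\mathcal Y$ and $\mathcal Z$,
\begin{equation}\label{norms}
\|S_v^*\xi\|^2=\frac{q^jQ_i}{d_j^2},\qquad\|T_w\xi\|^2=\frac{q^lQ_{k'}^{-1}}{d_l^2},\qquad\|T_w\|^2\le\|z^l_{0i'}\|^2\le q^lQ_{i'} .
\end{equation}
For a set $\cW$ of indices $w$, define
\[
\theta^\cW(x\ot x')=d_n\sum_v\sum_{w\in\cW}Q_kQ_{k'}\,h\big(u_w^*u_v^*\,\Pi_n(x)\big)\,\langle S_vT_wx'\xi,\xi\rangle .
\]

Let $\iota_H:H_n\to H_j\ot H_l$ and $\iota_V:V_n\to V_j\ot V_l$ be corresponding isometric intertwiners. They also intertwine the modular matrices. When $\cW$ is the set of all indices, \eqref{orth} gives
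\[
\theta^\cW(u^n_{rs}\ot x')=\big\langle(\iota_H^*S_{13}T_{23}\,\iota_H)_{rs}\,x'\xi,\xi\big\rangle,
\]
where $S=(S_v)$ and $T=(T_w)$. By \eqref{basis}, $\iota_V^*(e^j_j\ot e^l_0)=\binom nj_{q^2}^{-1/2}e^n_j$. The multiplication rules then show that $\iota_H^*S_{13}T_{23}\iota_H=\binom nj_{q^2}^{-1}(u^{n,j}_{rs})_{r,s}$. Thus, for any partition of the indices into $\cW_1$ and $\cW_2$,
\begin{equation}\label{partition}
\theta_{j,l}=\binom nj_{q^2}\big(\theta^{\cW_1}+\theta^{\cW_2}\big),\qquad\binom nj_{q^2}\le\prod_{r\ge1}(1-q^{2r})^{-1}.
\end{equation}

We estimate $\theta^\cW$ in two ways. Let $\xi_h$ be the cyclic vector of $h$. First, by \eqref{kms}, $\theta^\cW(X)=d_n\langle(\Pi_n\ot\id)(X)\eta',\eta\rangle$, where
\[
\eta=\sum_vQ_k\,u_v\xi_h\ot S_v^*\xi,\qquad\eta'=\sum_{w\in\cW}Q_{i'}^{-1}u_w^*\xi_h\ot T_w\xi .
\]
These sums are orthogonal. By \eqref{orth} and \eqref{norms}, $\|\eta\|^2=q^j/d_j$ and $\|\eta'\|^2=q^ld_l^{-3}\sum_{w\in\cW}Q_w^{-1}$. Since $d_n\le d_jd_l$ and $d_nq^n\le(1-q^2)^{-1}$, we get
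\begin{equation}\label{first}
\|\theta^\cW\|^2\le\frac{\|\Pi_n\|_{cb}^2}{1-q^2}\sum_{w\in\cW}Q_w^{-1}d_l^{-2}.
\end{equation}

Second, $\theta^\cW(X)=\langle X(\xi_h\ot\xi),\zeta\rangle$, where
\[
\zeta=d_n\sum_v\sum_{w\in\cW}Q_kQ_{k'}\,\Pi_n(u_vu_w)\xi_h\ot T_w^*S_v^*\xi .
\]
The vectors $(d_nQ_r)^{1/2}u^n_{rs}\xi_h$ are orthonormal, and $\Pi_n(u_vu_w)$ is the corresponding entry of $\iota_HU^n\iota_H^*$. Hence the family of vectors $(d_nQ_kQ_{k'})^{1/2}\Pi_n(u_vu_w)\xi_h$ is the image of an orthonormal family under a contraction. With \eqref{norms}, this gives
\begin{equation}\label{second}
\|\theta^\cW\|^2\le d_n\sum_v\sum_{w\in\cW}Q_kQ_{k'}\|T_w\|^2\|S_v^*\xi\|^2\le\frac1{1-q^2}\sum_{w\in\cW}Q_w .
\end{equation}

Use \eqref{first} for $\cW_1=\{w:Q_wd_l\ge1\}$ and \eqref{second} for its complement $\cW_2$. For $0<\beta<1$, each term of the two sums is at most $d_l^{-1}(Q_wd_l)^{-\beta}$. By \eqref{partition} and \eqref{growth}, there are constants $C,C'$ independent of $j$ and $l$ such that
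\[
\|\theta_{j,l}\|^2\le C\,\|\Pi_n\|_{cb}^2\,d_l^{-1-\beta}(\Tr Q_l^{-\beta})^2\le C'\,\|\Pi_n\|_{cb}^2\,e^{l(2g(\beta)-(1+\beta)g(1))}.
\]
The function $2g(\beta)-(1+\beta)g(1)$ vanishes at $\beta=1$, where its derivative is $2g'(1)-g(1)>0$. So it is negative for some $\beta\in(0,1)$. Since $l\ge n/2$, Freslon's bound shows that $\|\theta_{j,l}\|$ decays exponentially in $j+l$.
\end{proof}

\begin{theorem}\label{main}
Let $\G$ be the dual of $O_F^+$, where $F\in GL_N(\mathbb C)$, $F\overline F=\pm1$ and $N\ge3$. Let $\cM=\G\ltimes H^\infty(\G)$. The following are equivalent.
\begin{enumerate}
\item $2\Tr(Q_1\log Q_1)\le(q^{-1}-q)\log q^{-1}$.
\item The inclusion $L^\infty(O_F^+)\subset\cM$ is tight.
\item $\cM$ is a minimal injective extension of $L^\infty(O_F^+)$.
\item $L^\infty(O_F^+)'\cap\cM=Z(\cM)$.
\item The inclusion $L^\infty(O_F^+)\subset\cM$ is not quasi-split.
\end{enumerate}
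\end{theorem}
\begin{proof}
The implication (1)$\Rightarrow$(2) is Proposition~\ref{rigid}, and (2)$\Rightarrow$(3) follows from Lemmas~\ref{tight} and~\ref{model}.

If (4) fails, choose a projection $p\in\cL'\cap\cM$ that is not central in $\cM$. Then $p\cM p+(1-p)\cM(1-p)$ is a proper injective intermediate subalgebra. This proves (3)$\Rightarrow$(4).

Suppose that (4) holds and the inclusion is quasi-split. Then $\cL\vee\cM'=Z(\cM)'$ is of type I, and it is a direct summand of $\cL\vtp\cM'$. So $\cL$ has a non-zero type I summand, which contradicts Theorem~\ref{minus}. This proves (4)$\Rightarrow$(5).

Finally, (5)$\Rightarrow$(1) is Proposition~\ref{split}.
\end{proof}

\begin{remark}
Both alternatives occur for $N=3$. Let $F$ be antidiagonal with entries $t^{1/2},1,t^{-1/2}$. For $t=2$, the two sides of \eqref{threshold} are approximately $2.08$ and $3.33$. The extension is then minimal, although $\G$ is not of Kac type. For $t=3$, they are approximately $5.86$ and $5.41$, and the extension is not minimal. In both cases $\nu^+$ is SAT and, by Lemma~\ref{stat}, conditions (i)--(iv) of Theorem~\ref{kac} hold with $\hH$ trivial. So the Kac assumption cannot be deleted from Theorem~\ref{kac} or from \cite[Theorem 5.2]{KKM}.
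\end{remark}

\end{document}
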